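\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\BB{\mathcal{B}}
\def\LL{\mathcal{L}}
\def\NN{\mathcal{N}}
\def\Op{\operatorname{Op}}
\def\dd{\mathsf{d}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[The weak Flandrin conjecture for two degrees of freedom]{The weak Flandrin conjecture\\ for two degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Motivated by the phase space description of a quantum Zeno subspace, we study the operator whose Weyl symbol is the characteristic function of a convex subset of $\R^4$. We prove that its norm is bounded by an absolute constant. This is the weak form of Flandrin's conjecture for two degrees of freedom; for one degree of freedom it was proved recently. A finer estimate shows that every convex set has an intrinsic analogue of the Airy layer, and that the part of the symbol lying between this layer and the boundary contributes an operator of small norm.
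\end{abstract}

\section{Introduction}

The Wigner function describes a quantum state by a density on phase space that takes both signs. For $u,v\in\mathcal S(\R^d)$ and $x=(q,\xi)\in\R^{2d}$, set
$$
W_{u,v}(x)=\frac1{(2\pi\hbar)^d}\int u(q+y/2)\,\overline{v(q-y/2)}\,e^{-i\xi\cdot y/\hbar}\,dy .
$$
The operator with Weyl symbol $a$ is defined by $\langle v,\Op(a)u\rangle=\int a\,W_{u,v}$. If $a=\chi_D$ is the characteristic function of a region $D$, then $\Op(\chi_D)$ is in general not a projection, and it may even be unbounded~\cite[Ch.~6]{Lerner}.

Flandrin~\cite{Flandrin} proved that $\Op(\chi_D)\le1$ for a disk and conjectured the same for every convex set. Ellipses and hyperbolic regions were analysed in~\cite{BDW,WB}, and Euclidean balls of any dimension in~\cite{LO}. Delourme, Duyckaerts and Lerner~\cite{DDL} then disproved the conjecture with a square. What remains is the \emph{weak Flandrin conjecture}, which asks for a bound independent of the convex set. It was formulated by Lerner~\cite[Conjecture 8.4.2]{Lerner}, and it is stated in $\R^{2d}$ by Bennett, Guti\'errez, Nakamura and Oliveira~\cite[Section 10]{BGNO}, who relate it to the Mizohata--Takeuchi conjecture. The case $d=1$ was recently settled in~\cite{planar}. For $d=2$ the published bounds concern special families, such as half-spaces, balls and products of planar sets.

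A related question appears in the work of Cunden, Facchi and Ligab\`o~\cite{CFL} on quantum Zeno dynamics. They show that the Weyl symbol of the projection onto the first $N$ oscillator levels is close to the characteristic function of a disk, smoothed by an Airy function across a layer of width $\hbar^{2/3}$. They identify the layer by conjugating with scaling unitaries, one adapted to the bulk and one to the edge. Read backwards, their result suggests that $\Op(\chi_D)$ should behave like a projection up to a boundary layer.

We answer the following question: \emph{for two degrees of freedom, is $\Op(\chi_D)$ bounded uniformly over all convex sets $D$?}

\subsection{Quantization of convex sets}

The answer is yes.

\begin{thm}[Uniform bound]\label{thm:main}
There is an absolute constant $C$ such that, for every convex set $D\subset\R^4$, every $\hbar>0$ and all $u,v\in\mathcal S(\R^2)$,
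$$
\Big|\int_D W_{u,v}(x)\,dx\Big|\le C\,\|u\|\,\|v\| .
$$
\end{thm}

\begin{rem}
Taking $D=D_0\times\R^2$ recovers the planar theorem of~\cite{planar}, which we do not use, and shows that $C$ cannot be $1$. Integrating over level sets gives $\|\Op(a)\|\le C\sup a$ for every nonnegative quasi-concave symbol on $\R^4$, in particular for every log-concave one.
\end{rem}

The second result describes the boundary layer. From now on $D$ is open, bounded and convex, with smooth boundary; no estimate depends on the smoothness. The \emph{Macbeath region} of $x\in D$ is
$$
M_x=\{w\in\R^4: x+w\in\overline D,\ x-w\in\overline D\}.
$$
Let $|w|_x$ be the norm with unit ball $M_x$, and let $E_x$ be the John ellipsoid, so that $E_x\subset M_x\subset2E_x$. By Williamson's theorem there are linear symplectic coordinates $(z_1,z_2)\in\R^2\times\R^2$ in which
\begin{equation}\label{eq:Will}
E_x=\big\{|z_1|^2/\alpha_1(x)+|z_2|^2/\alpha_2(x)\le1\big\},\qquad \alpha_1(x)\le\alpha_2(x).
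\end{equation}
Fix constants $c_0,c_1,\dots$. A symbol $a$ is \emph{admissible} if it vanishes outside $D$, is smooth in $D$, and satisfies $|\partial_w^ka(x)|\le c_k|w|_x^k$ there for all $k$ and $w$.

\begin{thm}[Estimate at the boundary]\label{thm:edge}
There are an absolute constant $c>0$ and a constant $C$, depending only on the $c_k$, with the following property. If $0<\delta\le1$ and $a$ is an admissible symbol that vanishes wherever $\alpha_1(x)>\delta\hbar$, then $\|\Op(a)\|\le C\delta^{c}$.
\end{thm}

\begin{rem}
At depth $h$ in the unit disk, the Macbeath region has sides of order $h$ and $\sqrt h$. Its area is of order $\hbar$ when $h$ is of order $\hbar^{2/3}$. Thus the set where $\alpha_1$ is comparable to $\hbar$ plays the role of the Airy layer of~\cite{CFL}.
\end{rem}

\begin{rem}
The dimension is used in Lemmas~\ref{lem:trans}, \ref{lem:blocks} and~\ref{lem:cross}. We make no claim for $d\ge3$, and we do not determine the best constant in Theorem~\ref{thm:main}.
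\end{rem}

\subsection{Strategy of the proof and relation to earlier work}

There are three main steps.
\begin{enumerate}
\item A Wigner function cannot concentrate on a set of bounded volume where $\alpha_1\ll\hbar$. Concentration would force additive structure, and convexity excludes it.
\item An induction on scales turns this into the bound $R^\varepsilon\delta^c$ for the matrix of $\Op(a)$ between coherent states in two balls of radius $R$.
\item Macbeath regions of very different shapes give almost orthogonal operators, with a power gain. This allows us to take $R$ polynomial in $1/\delta$, and so removes the factor $R^\varepsilon$.
\end{enumerate}

Several tools come from elsewhere. Coverings by Macbeath regions are classical in convex geometry~\cite{Macbeath,BL}. We use them as a slowly varying metric in the sense of H\"ormander~\cite{Hormander}, with almost orthogonality arguments in the spirit of Cotlar--Stein and Bony--Lerner~\cite{BoL}. The cube counting in the first step is that of Gowers norms~\cite{Gowers}. The dichotomy in the second step is modelled on Bourgain and Guth~\cite{BG}. Its geometry is that of Berry's chords~\cite{Berry} and of the outer billiard~\cite{Tab}. The final localization uses a covering theorem of Lang and Schlichenmaier~\cite{LS}, in a way familiar from coarse geometry~\cite{CTWY}.

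\subsection{Outline of the paper}

Section~\ref{sec:not} fixes the notation, and Section~\ref{sec:scal} explains the relevant scales informally. Section~\ref{sec:proofs} contains the proofs. A lemma on convex functions of two variables is proved in Appendix~\ref{app}.

\section{Notation, preliminaries, cells and coherent states}\label{sec:not}

A dilation of $D$ reduces everything to $\hbar=1$. The symplectic form is $\omega(v,w)=Jv\cdot w$, and linear forms are identified with vectors. We write $B_r$ and $B(x,r)$ for Euclidean balls, $M^\circ$ for the polar of $M$, and $\|n\|_M=\sup_{w\in M}|n\cdot w|$. The signs $\lesssim$ and $\asymp$ hide constants that depend only on the $c_k$ and on the parameters in subscripts. For symmetric convex sets they refer to inclusions. The letters $C,c$ denote such constants.

We use the symplectic covariance of $\Op$ and Moyal's identity~\cite{Folland}. The latter gives
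\begin{equation}\label{eq:Moyal}
\|W_{u,v}\|_{2}\lesssim\|u\|\,\|v\|,\qquad |W_{u,v}(x)|^2=C\,(W_{u,u}*W_{v,v})(2x).
\end{equation}

\subsection*{Macbeath regions}
Let $\LL$ be the cone of affine functions that are positive on $D$. Put
$$
K(x,y)=\sup_{\ell\in\LL}\frac{\ell(x)}{\ell(y)},\qquad \dd(x,y)=\log\max\{K(x,y),K(y,x)\},
$$
and $N_x=\{d\ell:\ell\in\LL,\ \ell(x)\le1\}$. Since $|w|_x=\sup_{\LL}|d\ell(w)|/\ell(x)$, we have
\begin{equation}\label{eq:M}
M_x^\circ=\operatorname{conv}(\pm N_x),\qquad M_x\subset K(x,y)M_y,\qquad |y-x|_x=\sup_\LL\Big|\frac{\ell(y)}{\ell(x)}-1\Big| .
\end{equation}

Let $\BB_x$ be the unit ball of the coordinates~\eqref{eq:Will}. Then
\begin{equation}\label{eq:blob}
\sqrt{\alpha_1}\,\BB_x\subset M_x\subset2\sqrt{\alpha_2}\,\BB_x,\qquad JM_x^\circ\subset\alpha_1^{-1/2}\BB_x .
\end{equation}
Relative to $\BB_x$, the semi-axes of $\BB_y$ are $\lambda_1\ge\lambda_2\ge\lambda_2^{-1}\ge\lambda_1^{-1}$, where $\lambda_k=\lambda_k(x,y)$ is symmetric in $x,y$.

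The matrix of $\BB_x$ is the geometric mean of the matrices of $E_x$ and $JE_x^\circ$. The geometric mean is homogeneous and monotone, and it commutes with exterior powers~\cite[Ch.~4]{Bhatia}. Hence, if $\mu_1\ge\dots\ge\mu_4$ are the semi-axes of $E_y$ relative to $E_x$,
\begin{equation}\label{eq:gm}
\lambda_1^2\le\frac{\mu_1}{\mu_4}\lesssim K(x,y)K(y,x),\qquad \lambda_1^2\lambda_2^2\le\frac{\mu_1\mu_2}{\mu_3\mu_4}.
\end{equation}
In particular $M_x\asymp M_y$ implies $\BB_x\asymp\BB_y$. It also implies $\alpha_1(x)\asymp\alpha_1(y)$, because $1/\alpha_1(x)$ is the maximum of $\omega$ on $E_x^\circ\times E_x^\circ$.

\subsection*{Cells}
Suppose that norms $|\cdot|_x$ are given on an open set, and that $|y-x|_x\le1/8$ implies that $y$ is in the set and $|\cdot|_y\asymp|\cdot|_x$. The construction in~\cite[Section 1.4]{Hormander} gives points $x_i$ and a smooth partition of unity $\theta_i$ with
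$$
\operatorname{supp}\theta_i\subset Q_i=\{|y-x_i|_{x_i}\le1/32\},\qquad |\partial_w^k\theta_i|\lesssim_k|w|_{x_i}^k .
$$
Moreover, every ball $\{|y-x|_x\le1/16\}$ meets boundedly many of the doubled cells $Q_i^+=\{|y-x_i|_{x_i}\le1/16\}$.

By~\eqref{eq:M} this applies to the Macbeath norms on $D$, and we write $M_i,E_i,\BB_i$ for the objects at $x_i$. Comparing volumes gives
\begin{equation}\label{eq:growth}
\#\{j:\dd(x_i,x_j)\le L\}\lesssim e^{8L}.
\end{equation}

\subsection*{Coherent states}
Let $\phi_p$, $p\in\R^4$, be the standard coherent states, and let $Vu(p)=(2\pi)^{-1}\langle\phi_p,u\rangle$. This is an isometry into $L^2(\R^4)$. We always relate a pair of points $(p',p)$ to a pair $(x,n)$ by
$$
p=x+Jn,\qquad p'=x-Jn .
$$
Up to a constant factor, $W_{\phi_p,\phi_{p'}}(y)$ equals $e^{-|y-x|^2\pm2in\cdot y}$. The kernel $k_a$ of $V\Op(a)V^*$ therefore satisfies
\begin{equation}\label{eq:ker}
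|k_a(p',p)|=C\,\Big|\int a(y)\,e^{-|y-x|^2\pm2in\cdot y}\,dy\Big|\lesssim\sup|a| .
\end{equation}
We identify a kernel with its operator on $L^2(\R^4)$.

The coherent states and the isometry associated with $\BB_i$, in place of $B_1$, are denoted by $\phi^i_p$ and $V_i$. By Moyal's identity,
\begin{equation}\label{eq:overlap}
|\langle\phi^i_x,\phi^j_y\rangle|\lesssim(\lambda_1\lambda_2)^{-1/2}e^{-c|x-y|_{ij}^2},
\end{equation}
where $\lambda_k=\lambda_k(x_i,x_j)$ and $|\cdot|_{ij}$ is the norm with unit ball $\BB_i+\BB_j$.

\section{Scaling regimes}\label{sec:scal}

This section is informal and is not used in the proofs. After a metaplectic rescaling, the piece of the symbol in the cell $Q_i$ is a bump on the ellipsoid~\eqref{eq:Will}. If $\alpha_1\gg1$, its quantization is close to a phase space cutoff; this is the bulk. If $\alpha_1\ll1$, it has norm at most of order $\alpha_1$, but it connects points that are far apart.

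By~\eqref{eq:ker}, these long chords come mainly from pairs $(x,n)$ near
$$
Z=\{(x,n):x\in\overline D,\ \text{$n$ or $-n$ lies in the normal cone of $\overline D$ at $x$}\}.
$$
Chords near $Z$ can be grouped into blocks of smaller symplectic size, which suggests an induction. Chords of length $r$ far from $Z$ come from ridges of width $1/r$. In a ball of radius $r$ in $\R^{2d}$ these fill a volume of order at most $r^{2d-4}$. For $d=2$ this volume is bounded, and any gain beyond the $L^1$ bound is enough.

A separate difficulty is that distant cells need not be almost disjoint. In a planar quadrant, the triples of all the cells contain the vertex. Their orthogonality comes from the uncertainty principle and decays only like a fixed power, so the cells have to be counted carefully.

\section{Proofs}\label{sec:proofs}

\subsection{Thin sets}

\begin{lem}\label{lem:ridge}
The set of $x\in D\cap B(x_0,r)$ for which $E_x$ has two semi-axes of length at most $s$ has measure $\lesssim r^2s^2$.
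\end{lem}

\begin{proof}
Let $x$ be such a point, and let $\nu=\max\{|n|:n\in N_x\}$. Some signed coordinate $\tau$ satisfies $\partial_\tau\ell\ge\nu/2$ for some $\ell\in\LL$ with $\ell(x)\le1$. There are eight choices of $\tau$, and we fix one. Write $x=(\tau,z)$, and let $f(z)=\min\{\tau':(\tau',z)\in\overline D\}$. The depth $h=\tau-f(z)$ is at most $2/\nu$.

Let $f_1$ be the affine function tangent to $f$ at $z$. Then $\ell_1=(\tau-f_1)/h$ belongs to $\LL$ and $\ell_1(x)=1$, so $|d\ell_1|\le\nu\le2/h$. Since $M_x^\circ$ contains a two-dimensional disk of radius $\gtrsim1/s$, there is $\ell_2\in\LL$ with $\ell_2(x)\le1$ and $\operatorname{dist}(d\ell_2,\R\,d\ell_1)\gtrsim1/s$.

The $\tau$-derivative of $\ell_1+\ell_2/4$ lies between $1/(2h)$ and $3/(2h)$. Hence this function is a multiple of $\tau-f_2$, where $f_2\le f$ is affine and
$$
f_2(z)\ge f(z)-2h,\qquad |\nabla f_2|\le5,\qquad |\nabla f_1-\nabla f_2|\gtrsim h/s .
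$$
Let $\tilde f$ be the supremum of all affine minorants of $f$ with slope at most $5$. For one of the three vectors $w=Cs\,e_k$ we obtain
$$
\tilde f(z+w)+\tilde f(z-w)-2\tilde f(z)\ge|(\nabla f_1-\nabla f_2)\cdot w|-2h\ge h .
$$
The function $\tilde f$ is convex and $5$-Lipschitz. The integral of this second difference along any line parallel to $w$ is therefore at most $10|w|^2$. Integrating in the two remaining variables proves the claim.
\end{proof}

\begin{lem}\label{lem:thin}
Let $\kappa=1/1920$ and $0<\delta\le1$. If $X\subset\{x\in D:\alpha_1(x)\le\delta\}$ is measurable and $\|u\|=\|v\|=1$, then
$$
\int_X|W_{u,v}|\lesssim\delta^\kappa(1+|X|).
$$
\end{lem}

\begin{proof}
Write $W=W_{u,v}$, $m=1+|X|$ and $b=\sqrt\delta$. In any symplectic coordinates, Minkowski's inequality and~\eqref{eq:Moyal} in the variable $z_2$ give
$$
\|W(z_1,\cdot)\|_2\lesssim\int\|u(q_1+y/2,\cdot)\|\,\|v(q_1-y/2,\cdot)\|\,dy\lesssim1 .
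$$
Hence $\int_{y+4M_y}|W|^2\lesssim\delta$ for every $y\in X$.

Remove from $X$, one at a time, sets $y+4M_y$ with $y\in X$ that contain measure more than $b$ of what is left. After at most $m/b$ steps we reach a set $X_0$ with $|X_0\cap(y+4M_y)|\le b$ for all $y\in X$, and
\begin{equation}\label{eq:removed}
\int_{X\setminus X_0}|W|^2\lesssim m\delta/b .
\end{equation}

For a set $Y$ and $w\in(\R^4)^k$, let $Y_w=\bigcap_{e\in\{0,1\}^k}(Y-\sum_i e_iw_i)$. The measure of the $k$-cubes in $Y$ is $\Gamma_k(Y)=\int|Y_w|\,dw\le|Y|^{k+1}$. Note that $\Gamma_{k+1}(Y)=\int|Y_w|^2dw$. Put $Y=X_0$ and $\gamma_k=\Gamma_k(Y)/m^{k+1}$.

\emph{There are few $5$-cubes.} The five edges of such a cube are linearly dependent. After changing the base vertex $y$ and reordering, we have $w_5=-\sum_{i<5}t_iw_i$ with $0\le t_i\le1$. Then $y\pm w_5/4\in D$ by convexity, so $y+w_5\in X_0\cap(y+4M_y)$. It follows that $\gamma_5\lesssim b$.

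\emph{Hence there are few $2$-cubes.} Let $k\ge2$ and $\gamma_k>0$. Set $\theta=\gamma_k/(2k)$ and $P=\{w\in\R^4:|Y_w|\ge\theta m\}$, so that $|P|\le m/\theta$. The cubes with $w_1\notin P$ contribute at most $\int_{P^c}|Y_{w}|^kdw\le\theta m^{k+1}$ to $\Gamma_k$. So at least half of $\Gamma_k$ comes from $w\in P^k$. By Cauchy--Schwarz,
$$
\gamma_{k+1}\ge\gamma_k^2\theta^k/4\gtrsim_k\gamma_k^{k+2}.
$$
Taking $k=2,3,4$ gives $\gamma_2\lesssim b^{1/120}$.

By~\eqref{eq:Moyal}, the Fourier transform of $|W|^2$ is bounded in $L^1\cap L^\infty$, and so in $L^{4/3}$. Therefore
$$
\int_{X_0}|W|^2\lesssim\|\widehat{\chi_{X_0}}\|_4\asymp\Gamma_2(X_0)^{1/4}\lesssim m\,b^{1/480}.
$$
Together with~\eqref{eq:removed} and Cauchy--Schwarz, this proves the lemma.
\end{proof}

\subsection{Estimates of the kernel}

Fix $0<\delta\le1$. In this subsection $a$ is admissible and vanishes where $\alpha_1>\delta$. Define
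$$
\NN(R)=\sup\big\|\chi_{B(p_0',R)}\,k_a\,\chi_{B(p_0,R)}\big\| ,
$$
where the supremum is over all $D$, all such $a$, and all $p_0,p_0'$. The class of pairs $(D,a)$ is invariant under affine symplectic maps.

Let $f$ and $g$ be unit vectors supported in $B(p_0,r)$ and $B(p_0',r)$, with $r\ge1$. Their $L^1$ norms are $\lesssim r^2$, and $\langle g,k_af\rangle=\int aW$ with $W=W_{V^*f,V^*g}$. The function $W$ is a superposition of Gaussians centred in $B(x_0,r)$, so its $L^1$ norm outside $B(x_0,2r)$ is $O_N(r^{-N})$ for every $N$. Lemma~\ref{lem:thin} now gives
\begin{equation}\label{eq:base}
\NN(r)\lesssim_N r^4\delta^\kappa+r^{-N}.
\end{equation}
Away from the set $Z$ of Section~\ref{sec:scal} the factor $r^4$ can be almost removed.

\begin{lem}\label{lem:trans}
If $r\ge1$ and $\operatorname{dist}((x_0,n_0),Z)\ge20r$, then for $0<\varepsilon<1$ and every $N$,
$$
\big\|\chi_{B(p_0',r)}\,k_a\,\chi_{B(p_0,r)}\big\|\lesssim_{\varepsilon,N}r^{\varepsilon}\delta^\kappa+r^{-N}.
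$$
\end{lem}

\begin{proof}
Up to an error $O_N(r^{-N})$, we may multiply $a$ by a cutoff at scale $r$ supported in $B(x_0,3r)$. Put $\lambda=r^{\varepsilon/2}$. Call a cell \emph{resonant} if $\|n\|_{M_i\cap B_r}\le\lambda$ for some $n\in B(n_0,3r)$.

If $Q_i$ is not resonant, repeated integration by parts along a vector of $M_i\cap B_r$ gives
$$
|\widehat{a\theta_i}(\pm2n)|\lesssim_k\lambda^{-k}|Q_i\cap B(x_0,3r)|,\qquad n\in B(n_0,3r).
$$
By~\eqref{eq:ker}, these cells together contribute $O_{\varepsilon,N}(r^{-N})$.

The resonant part of $a$ is bounded, and it vanishes outside the set $X$ of points $x\in D\cap B(x_0,3r)$ such that $\alpha_1(x)\le\delta$ and $2\lambda M_x^\circ$ meets $B(n_0,4r)$. By Lemma~\ref{lem:thin}, it suffices to prove $|X|\lesssim\lambda^2$.

We use the following instance of the Br{\o}ndsted--Rockafellar principle~\cite{BR}: if $\ell\in\LL$ and $\ell(x)\le\gamma$, then $(x,\pm d\ell)$ is within $\sqrt{2\gamma}$ of $Z$. Indeed, let $x'$ be the point of $\overline D$ nearest to $x-d\ell$. Then $x-d\ell-x'$ is normal at $x'$, and so $|x-x'|^2\le d\ell(x-x')\le\gamma$.

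Let $x\in X$. By~\eqref{eq:M} there are $n_1,n_2\in2\lambda N_x$ with $|n_2|\le|n_1|$ and $n_1-n_2\in\pm B(n_0,4r)$. Write $n_2=sn_1+m$, with $m\perp n_1$ and $|s|\le1$. The point $(x,(1-s)n_1)$ is within $\sqrt{8\lambda}\le3r$ of $Z$, while $(x,n_1-n_2)$ is at distance at least $15r$ from $Z$. Hence $|n_1|\ge|m|\ge r$.

Both $n_1$ and $m$ belong to $4\lambda M_x^\circ$, so $E_x$ has two semi-axes $\lesssim\lambda/r$. Lemma~\ref{lem:ridge} gives $|X|\lesssim\lambda^2$.
\end{proof}

Next we cover a neighbourhood of $Z$ by blocks of small symplectic size.

\begin{lem}\label{lem:blocks}
Let $h$ be the support function of a nonempty compact convex set $D_1\subset\overline{B_2}$, and let $Z_+=\{(x,n):x\in D_1,\ n\cdot x=h(n)\}$. For $n_0\in\R^4$ and small $\eta>0$, there is a finite sum
$$
m(p',p)=\sum_j\psi_j(n)\,\chi_{U_j}(p)\,\chi_{U_j'}(p')
$$
with the following properties.
\begin{enumerate}
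\item[(a)] $m=1$ whenever $|n-n_0|\le1$ and $(x,n)$ is within $\eta^8$ of $Z_+$.
\item[(b)] $\|\widehat{\psi_j}\|_1\lesssim1$. No point lies in more than $C\log^3(1/\eta)$ of the sets $U_j$, and the same holds for the sets $U_j'$.
\item[(c)] $U_j$ and $U_j'$ lie in translates of $S_jB_{C\sqrt\eta}$, with $S_j$ symplectic and $\|S_j\|\lesssim_\eta1$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Construction.} Let
$$
\Theta(n)=\{w:|w|\le1,\ h(n+w)+h(n-w)-2h(n)\le\eta\}\supset B_{\eta/4}.
$$
On $n+\Theta(n)$, the function $h$ exceeds any of its supporting affine functions at $n$ by at most $\eta$. Hence, for $n'\in n+\frac12\Theta(n)$,
\begin{equation}\label{eq:Theta}
\tfrac14\Theta(n)\subset\Theta(n'),\qquad \partial h(n')-\partial h(n)\subset2\eta\,\Theta(n)^\circ .
\end{equation}
The first inclusion shows that the construction of Section~\ref{sec:not} applies to the norms with unit balls $\Theta(n)$. Let $\psi_i$ be the resulting partition of unity in the variable $n$, and $\Theta_i$ the unit balls at the centres. Then $\|\widehat{\psi_i}\|_1\lesssim1$.

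Let $\mathcal R_i$ be the set of $(x,n)$ within $\eta^8$ of $Z_+$ with $|n-n_0|\le1$ and $n\in\operatorname{supp}\psi_i$. Let $U_i$ and $U_i'$ be its images under $p$ and $p'$. By~\eqref{eq:Theta}, $\mathcal R_i$ lies in a translate of $3\eta\Theta_i^\circ\times\Theta_i$.

Choose symplectic coordinates in which the John ellipsoid of $J\Theta_i$ has the form~\eqref{eq:Will}, with radii $\rho_1,\rho_2$. The change of coordinates has norm $\lesssim_\eta1$. On $\mathcal R_i$, the $z_k$-component of $Jn$ varies by $O(\rho_k)$ and that of $x$ by $O(\eta/\rho_k)$. One of these two is $O(\sqrt\eta)$. Consequently, in these coordinates, two points of $\mathcal R_i$ have $p$-values at distance $O(\sqrt\eta)$ if and only if the same is true of their $p'$-values.

Cut $\R^4$ into cubes of side $\sqrt\eta$ in these coordinates. As terms of $m$, take $\psi_i(n)\chi_{U_i\cap\Delta}(p)\chi_{U_i'\cap\Delta'}(p')$ for all pairs of cubes $(\Delta,\Delta')$ that meet $\mathcal R_i$. Then (a) and (c) hold, and for given $i$ each cube occurs in boundedly many pairs.

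\emph{Overlap.} It remains to count the $i$ with $p\in U_i$, for a fixed $p$; the argument for $p'$ is the same. For each such $i$ there is $(x_i,n_i)\in Z_+$ with $n_i$ in the $i$-th doubled cell, $|n_i-n_0|\le2$ and $|x_i+Jn_i-p|\le2\eta^8$. The numbers $g_{ij}=h(n_i)-n_i\cdot x_j$ are nonnegative, and
$$
g_{ij}+g_{ji}=(n_i-n_j)\cdot(x_i-x_j)=O(\eta^8).
$$
Let $n_1,n_2$ be a farthest pair, and put $g(n)=h(n)-n\cdot x_1$. This function is nonnegative, sublinear and $4$-Lipschitz, and $g(n_i)=O(\eta^8)$.

We claim that the $n_i$ lie within $2\eta^2$ of boundedly many triangles, possibly degenerate, of bounded diameter, on which $g\le\eta/2$. This is clear if they all lie within $\eta^2$ of the segment $[n_1,n_2]$.

Otherwise some triangle $n_1n_2n_3$ has area $\gtrsim\eta^4$, and then so does $x_1x_2x_3$. We have $n_i\cdot(x_k-x_1)=g_{i1}-g_{ik}=O(\eta^8)$. Hence each $n_i$ is within $O(\eta^4)$ of the two-dimensional subspace orthogonal to $x_2-x_1$ and $x_3-x_1$. Its projection $\bar n_i$ satisfies $g(\bar n_i)=O(\eta^4)$.

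The points with $|\bar n_i|\le\eta^2$ are covered by the degenerate triangle $\{0\}$. Divide the others among eight sectors of angle $\pi/4$. In each sector, extend the two outermost vectors $\bar n_i$ to length $2\max_j|\bar n_j|$. This multiplies them by $O(\eta^{-2})$. Together with $0$, the extended vectors span a triangle that contains all the points of the sector, and $g=O(\eta^2)$ on it. Intersecting with a square of side $10$ that contains all the $\bar n_i$, and triangulating, proves the claim.

If $n\pm w$ lie in one of these triangles, then $cw\in\Theta(n)$. So $n+\frac1{32}\Theta(n)$ contains all points of the triangle whose barycentric coordinates $t_k'$ are related to those of $n$ by $|t_k'-t_k|\le c(t_k+\eta)$. The $2\eta^2$-neighbourhood of the triangle is therefore covered by $O(\log^3(1/\eta))$ sets $n+\frac1{16}\Theta(n)$. Each of these meets boundedly many doubled cells.
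\end{proof}

\begin{prop}\label{prop:scales}
For every $\varepsilon>0$ and $R\ge1$, we have $\NN(R)\lesssim_\varepsilon R^\varepsilon\delta^{\kappa/2}$.
\end{prop}

\begin{proof}
Fix a small $\eta$, and let $R$ be large in terms of $\eta$. Let $k$ be the restriction of $k_a$ to $B(p_0',R)\times B(p_0,R)$. On this set, $|x-x_0|\le R$ and $|n-n_0|\le R$.

Apply Lemma~\ref{lem:blocks}, translated to $x_0$ and dilated by $R$, to $\overline D\cap\overline{B(x_0,2R)}$. This gives a function $m_+$. Exchanging the roles of $p$ and $p'$ gives a function $m_-$. (If the intersection is empty, take $m_\pm=0$.) The product $(1-m_+)(1-m_-)$ vanishes at all points of our set within $\eta^8R$ of $Z$.

Each $\psi_j(n)$ is a superposition of functions $e^{i\zeta\cdot p}e^{-i\zeta\cdot p'}$, with bounded total mass. By (b) and Cauchy--Schwarz, any kernel $k'$ satisfies
\begin{equation}\label{eq:Schur}
\|m_\pm k'\|\lesssim\log^3(1/\eta)\max_j\|\chi_{U_j'}k'\chi_{U_j}\|\le\log^3(1/\eta)\,\|k'\| ,
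\end{equation}
where $m_\pm k'$ is the pointwise product.

Let $f$ be a unit vector supported in $U_j$ or $U_j'$, and apply the metaplectic operator of $S_j^{-1}$ to $V^*f$. By (c), the coherent state transform of the result has $L^1$ norm $O_{\eta,N}(R^{-N})$ outside a ball of radius $\vartheta R$, where $\vartheta=C\sqrt\eta$. By covariance,
$$
\|\chi_{U_j'}k\,\chi_{U_j}\|\le\NN(\vartheta R)+O_{\eta,N}(R^{-N}).
$$

Now write
$$
k=m_+k+m_-k-m_+m_-k+(1-m_+)(1-m_-)k .
$$
To estimate the last term, cut each of the two balls into $O_\eta(1)$ pieces of diameter at most $\eta^8R/20$. On every product of two pieces, either the term vanishes or Lemma~\ref{lem:trans} applies. Using~\eqref{eq:Schur}, we get
$$
\NN(R)\le C\log^6(1/\eta)\,\NN(\vartheta R)+O_{\eta,\varepsilon,N}\big(R^{\varepsilon}\delta^\kappa+R^{-N}\big).
$$
Choose $\eta$ so small that $\vartheta<1/2$ and $C\log^6(1/\eta)\le\vartheta^{-\varepsilon}$. Take $N=8/\kappa$. Iterate down to a radius $R_0\asymp_\varepsilon\delta^{-\kappa/8}$, and use~\eqref{eq:base} there. The result is
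$$
\NN(R)\lesssim_\varepsilon R^{\varepsilon}\big(R_0^4\delta^\kappa+(\delta^\kappa+R_0^{-N})\log(2R)\big)\lesssim_\varepsilon R^{2\varepsilon}\delta^{\kappa/2}.
$$
Radii below $R_0$ are covered by monotonicity.
\end{proof}

\subsection{Almost orthogonality of the cells}

In this subsection $A$ is a large parameter, and $\Lambda\ge A^{C_0}$ for a large absolute constant $C_0$. We write $X\lessapprox Y$ for $X\le A^CY$, with $C$ absolute and independent of $C_0$. We write $X\approx Y$ if also $Y\lessapprox X$. The same signs are used for inclusions of symmetric convex sets.

Two points $x,y\in D$ are said to \emph{cross} if
$$
\alpha_1(x),\alpha_1(y)\ge1/A,\qquad y-x\in A(\BB_x+\BB_y),\qquad \Lambda/A\le e^{\dd(x,y)}\le A\Lambda .
$$

\begin{lem}\label{lem:cross}
\emph{(i)} If $x$ and $y$ cross, then $\lambda_1(x,y)\approx K(x,y)\approx K(y,x)\approx\Lambda$. Moreover, there are a pair of conjugate signed coordinates $(t,\tau)$ of~\eqref{eq:Will} at $x$, and $\ell\in\LL$, such that
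\begin{equation}\label{eq:tl}
\ell(y)=1,\qquad \partial_\tau\ell\gtrapprox\Lambda,\qquad \|dt\|_{M_x}\lessapprox1 .
\end{equation}

\emph{(ii)} Fix $x$ and $1\le\lambda\le\Lambda^{19/20}$. The set $Y$ of points $y$ that cross $x$ and satisfy $\lambda/A\le\lambda_2(x,y)\le A\lambda$ has measure $|Y|\lessapprox\lambda$.
\end{lem}

\begin{proof}
(i) For $\ell\in\LL$ we have $\|d\ell\|_{\BB_y}\lessapprox\ell(y)$ by~\eqref{eq:blob}, and
$$
\ell(x)\le\ell(y)+A\big(\|d\ell\|_{\BB_x}+\|d\ell\|_{\BB_y}\big).
$$
Since $\BB_x\subset\lambda_1\BB_y$, this gives $K(x,y)\lessapprox\lambda_1$. By symmetry $K(y,x)\lessapprox\lambda_1$, and the first claim follows from~\eqref{eq:gm}.

Choose $\ell$ with $\ell(y)=1$ and $\ell(x)\approx\Lambda$. The displayed inequality gives $\|d\ell\|_{\BB_x}\gtrapprox\Lambda$, so $\partial_\tau\ell\gtrapprox\Lambda$ for some coordinate $\tau$. On the other hand, $\|d\ell\|_{M_x}\le\ell(x)\lessapprox\Lambda$. Hence the radius of $E_x$ in the $(t,\tau)$-plane is $\lessapprox1$.

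(ii) Use the coordinates~\eqref{eq:Will} at $x$, with origin $x$, so that $\BB_x=B_1$. We may assume that the pair $(t,\tau)$ in~\eqref{eq:tl} is the same for all $y\in Y$. Write $y=(t,\tau,z)$, and let $f(t,z)=\min\{\tau':(t,\tau',z)\in\overline D\}$.

By (i), $|\partial_\tau|_y\lessapprox\Lambda$, $\|dt\|_{M_y}\lessapprox\Lambda$ and $|y|\approx\Lambda$. The first of these and~\eqref{eq:tl} show that the depth satisfies $\tau-f(t,z)\approx1/\Lambda$. Let $X_t$ be the set of $z$ such that $(t,\tau,z)\in Y$ for some $\tau$. Since $X_t$ is empty unless $|t|\lessapprox\Lambda$, it is enough to prove $|X_t|\lessapprox\lambda$. We verify the hypotheses of Lemma~\ref{lem:planar} for $F=|t|f(t,\cdot)$.

Fix $y\in Y$. Let $f_1$ be tangent to $f$ at $(t,z)$, and put $\ell_1=\Lambda(\tau-f_1)\in\LL$. Then $\ell_1(y)\approx1$. Consider the vectors
$$
e=Jd\ell_1,\qquad e'=\partial_\tau/\Lambda=\pm J\,dt/\Lambda,\qquad\text{for which}\quad|\omega(e,e')|=1 .
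$$
The forms $d\ell_1$ and $dt/\Lambda$ are $\lessapprox1$ on $M_y$. By~\eqref{eq:blob}, both $e$ and $e'$ lie in $A^C\BB_y$, and hence in $A^CM_y$. In particular $|e|\lessapprox\Lambda$, so $|\nabla f|\lessapprox1$.

Let $H=\{dt=d\ell_1=0\}$ be the symplectic complement of $e,e'$. The projection onto $H$ along $e$ and $e'$ is
$$
\Pi w=w\pm\Lambda^{-1}dt(w)\,e-d\ell_1(w)\,e' .
$$
It has norm $\lessapprox1$ for each of the unit balls $B_1$, $\BB_y$ and $M_y$. With $\Delta=\BB_y\cap H$ and $\Theta=M_y\cap H$, it follows that
\begin{equation}\label{eq:split}
\BB_y\approx[-e,e]+[-e',e']+\Delta,\qquad M_y\approx[-e,e]+[-e',e']+\Theta .
\end{equation}
We identify $H$ with the $z$-plane by the coordinate projection. This preserves $\omega$ and distorts lengths by at most $A^C$.

Put $\beta=\alpha_2(y)^{1/2}$. Taking volumes in~\eqref{eq:split}, we see that $\Delta$ has area $\approx1$ and $\Theta$ has area $\gtrapprox\beta^2$. Since $\Theta\subset2\beta\Delta$, we conclude that $\Theta\approx\beta\Delta$.

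For $w\in\Delta$ we have $\Lambda|w|\le|e\wedge w|\lessapprox\lambda_1\lambda_2$, so $\operatorname{diam}\Delta\lessapprox\lambda$. Conversely,~\eqref{eq:split} gives $\lambda\lessapprox\operatorname{diam}\Delta+1/\Lambda$. Thus $\Delta$ has semi-axes $\approx\lambda$ and $\approx1/\lambda$.

From $y\in A(B_1+\BB_y)$ we get $\Pi y\in A^C(B_1+\Delta)$. In particular $|\Pi y|\lessapprox\Lambda^{19/20}$. As $|y|\approx\Lambda$ and $|d\ell_1(y)e'|\lessapprox1$, it follows that $|t|\approx\Lambda$. The $z$-component of $\Pi y$ is $z\pm J\nabla F(z)$, with a sign that depends only on $t$.

It remains to compare $\Theta$ with $\Theta_z=\{w:F(z+w)+F(z-w)-2F(z)\le1\}$. If $w\in\Theta$, then $y\pm w\in\overline D$. The second difference of $f$ is then at most twice the depth, so $w\in A^C\Theta_z$.

Conversely, let $w\in H$ have its $z$-component in $\Theta_z$. Then $y\pm w+s_\pm e'\in\overline D$ for some $|s_\pm|\lessapprox1$. Hence $|d\ell(w)|\lessapprox\ell(y)$ for all $\ell\in\LL$, that is, $w\in A^C\Theta$.

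So $\Theta_z\approx\beta\Delta$, and Lemma~\ref{lem:planar} applies with a power of $A$ in place of $A$.
\end{proof}

Let $0<\delta\le1$, and let $I$ be a finite set of cells with $\alpha_1(x_i)\ge\delta$. Define
$$
\rho_i(p)=\big(1+\operatorname{dist}_{\BB_i}(p,Q_i)\big)^{-N},\qquad \Phi_i=\rho_iV_i:L^2(\R^2)\to L^2(\R^4),
$$
where the distance is measured in the norm with unit ball $\BB_i$, and $N$ is a large absolute constant. Let $\Phi=(\Phi_i)_{i\in I}$ and $G=\Phi\Phi^*=(\Phi_i\Phi_j^*)_{i,j\in I}$. For an integer $L\geq0$, let $G^{(L)}$ consist of the entries with $L\le\dd(x_i,x_j)<L+1$.

\begin{prop}\label{prop:Gram}
If $L\ge C(1+\log(1/\delta))$, then $\|G^{(L)}\|\lesssim e^{-L/100}$. Consequently $\|G\|\lesssim\delta^{-C}$.
\end{prop}

\begin{proof}
The second statement follows from the first,~\eqref{eq:growth} and $\|\Phi_i\|\le1$.

Put $\Lambda=e^L$ and $A=\Lambda^\varepsilon$, where $\varepsilon>0$ is a small absolute constant, and take $N\ge9/\varepsilon$. The assumption on $L$ ensures that $A\ge C/\delta$ and $A\ge L$. We apply Lemma~\ref{lem:cross} with $A^2$ in place of $A$.

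Let $\Omega_i=Q_i+A\BB_i$. By~\eqref{eq:growth}, we may replace $\rho_i$ by $\rho_i\chi_{\Omega_i}$ at a cost $O(\Lambda^8A^{-N})=O(1/\Lambda)$. The entry $\Phi_i\Phi_j^*$ then has a kernel supported in $\Omega_i\times\Omega_j$ and bounded by~\eqref{eq:overlap}. The part of this kernel where $|x-y|_{ij}>A$ has norm $\lesssim\Lambda e^{-cA^2}$ by Schur's test, and is negligible. So only those pairs $(i,j)$ matter for which a point of $Q_i$ crosses a point of $Q_j$. We divide them into two classes.

\emph{Pairs with $\lambda_2(x_i,x_j)\le\Lambda^{19/20}$.} There are $O(L)$ dyadic ranges $\lambda\le\lambda_2<2\lambda$, and we fix one. Fix $i$ and $x\in\Omega_i$, and choose $\bar x\in Q_i$ with $x-\bar x\in A\BB_i$. Let $Y$ be the set of Lemma~\ref{lem:cross}(ii) for $\bar x$, and let $S_j=\Omega_j\cap(x+A(\BB_i+\BB_j))$.

Every $y\in S_j$ is within $A\BB_j$ of some $\bar y\in Q_j$, and $\bar y+A^{-1}\BB_j\subset Y\cap Q_j^+$. Therefore
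$$
A^{-4}|S_j|\lesssim\int_{S_j}|Y\cap Q_j^+\cap(y+2A\BB_j)|\,dy\lesssim A^4|Y\cap Q_j^+| .
$$
Summing over $j$ gives $\sum_j|S_j|\lessapprox|Y|\lessapprox\lambda$. The kernel is $\lessapprox(\Lambda\lambda)^{-1/2}$, and the roles of $i$ and $j$ are symmetric. By Schur's test, these pairs contribute $\lessapprox(\lambda/\Lambda)^{1/2}\le\Lambda^{-1/40}$.

\emph{Pairs with $\lambda_2(x_i,x_j)>\Lambda^{19/20}$.} Take $t$ and $\ell$ from~\eqref{eq:tl}, with $t$ centred at a point of $Q_i$. Then
$$
|t|\lessapprox1\ \text{on }\Omega_i,\qquad|\ell|\lessapprox1\ \text{on }\Omega_j,\qquad|\omega(dt,d\ell)|\gtrapprox\Lambda .
$$
The image of the measure $|V_iu|^2dp$ under $t$ is the spectral measure of $\Op(t)$ in $u$, convolved with a Gaussian of variance $\frac12\|dt\|_{\BB_i}^2\lessapprox1$. Up to a negligible error, we may therefore multiply $\chi_{\Omega_i}V_i$ on the right by the spectral projection $\chi(|\Op(t)|\le A^C)$. The same holds for $j$ and $\ell$.

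The product of these two projections has norm $\lessapprox\Lambda^{-1/2}$, by the Hilbert--Schmidt bound in one degree of freedom. Thus each entry has norm $\lessapprox\Lambda^{-1/2}$.

To count the indices $j$ for a fixed $i$, use linear coordinates in which $E_i$ is the unit ball. The semi-axes of $E_j$ satisfy $\Lambda^{-1}\lesssim\mu_4\le\mu_1\lesssim\Lambda$. By~\eqref{eq:gm}, $\mu_2/\mu_3\gtrapprox\Lambda^{19/10}$. Hence $\mu_2\gtrapprox\Lambda^{9/10}$ and $\mu_3\lessapprox\Lambda^{-9/10}$.

Each $Q_j$ thus has volume $\gtrapprox\Lambda^{-1/5}$. They all lie in a ball of radius $C\Lambda$, so by Lemma~\ref{lem:ridge} their union has volume $\lessapprox\Lambda^{1/5}$. There are therefore $\lessapprox\Lambda^{2/5}$ of them, and the symmetric count is the same. These pairs contribute $\lessapprox\Lambda^{-1/10}$.

Choosing $\varepsilon$ small enough completes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:edge}}

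Let $a$ be admissible. For a finite set $I$ of cells, put $T_I=\sum_{i\in I}\Op(a\theta_i)$.

Suppose that $\alpha_1(x_i)\ge\delta$ on $I$, with $\delta\le1$. In the coordinates~\eqref{eq:Will} at $x_i$, the derivatives of $a\theta_i$ of order $k$ are $O_k(\delta^{-k/2})$. By~\eqref{eq:ker}, the kernel of $V_i\Op(a\theta_i)V_i^*$ decays rapidly in $p-p'$ and in the distance of $(p+p')/2$ from $Q_i$. Schur's test gives $\Op(a\theta_i)=\Phi_i^*\Xi_i\Phi_i$ with $\|\Xi_i\|\lesssim\delta^{-C}$. With $\Xi=\bigoplus\Xi_i$, Proposition~\ref{prop:Gram} yields
\begin{equation}\label{eq:bulk}
T_I=\Phi^*\Xi\Phi,\qquad\|T_I\|\le\|G\|\,\|\Xi\|\lesssim\delta^{-C}.
\end{equation}

\begin{prop}\label{prop:layer}
If $0<\delta\le1$ and $\delta\le\alpha_1(x_i)<2\delta$ for all $i\in I$, then $\|T_I\|\lesssim\delta^{\kappa/4}$.
\end{prop}

\begin{proof}
By~\eqref{eq:bulk} we may assume that $\delta$ is small.

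The ellipsoids $\BB_i$ are points of the symmetric space $\mathrm{Sp}(4,\R)/\mathrm U(2)$, whose distance is comparable to $\log\lambda_1$. This space is a homogeneous Hadamard manifold, and so has finite Nagata dimension~\cite[Sections 2 and 3]{LS}. This means that there are constants $n_*$ and $C$ with the following property. For every $s>0$, the space is a union of sets of diameter at most $Cs$, divided into $n_*$ families, and distinct sets of the same family are at distance at least $s$.

Take $s=C_1\log(1/\delta)$ with $C_1$ large. It suffices to treat one family. So we may assume that $I$ is a disjoint union of clusters $U$, such that $\lambda_1(x_i,x_j)\le\delta^{-CC_1}$ within a cluster and $\lambda_1(x_i,x_j)\ge\delta^{-cC_1}$ between different clusters.

Let $G'$ be the part of $G$ that connects different clusters. By~\eqref{eq:gm}, its entries have $\dd(x_i,x_j)\ge L_0$ for an integer $L_0\asymp C_1\log(1/\delta)$. Removing the diagonal blocks of a matrix at most doubles its norm. Hence Proposition~\ref{prop:Gram} gives
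$$
\|G'\|\le2\sum_{L\ge L_0}\|G^{(L)}\|\lesssim\delta^{cC_1}.
$$
Now $T_I^*T_I=\sum_UT_U^*T_U+\Phi^*\Xi^*G'\Xi\Phi$. The norm of $\sum_UT_U^*T_U$ equals that of the matrix $(T_UT_{U'}^*)$, whose off-diagonal part has norm at most $\|G\|\|\Xi\|^2\|G'\|$. For $C_1$ large we conclude that
$$
\|T_I\|^2\le\max_U\|T_U\|^2+2\|G\|\,\|\Xi\|^2\|G'\|\le\max_U\|T_U\|^2+O(\delta).
$$

Fix a cluster $U$. By covariance we may assume that $M_i\supset\delta^{C_2}B_1$ for all $i\in U$, where $C_2\ge1$ is absolute. The symbol $a_U=\sum_{i\in U}a\theta_i$ is admissible with uniform constants, and it vanishes where $\alpha_1>C\delta$. Its derivatives of order five are $O(\delta^{-5C_2})$, so
$$
|k_{a_U}(p',p)|\lesssim\delta^{-5C_2}|p-p'|^{-5}.
$$
Let $R=\delta^{-6C_2}$, and cut $\R^4$ into cubes of side $R$. The pairs of cubes that do not touch contribute $O(\delta)$, by Schur's test. Each cube touches boundedly many others, so Proposition~\ref{prop:scales} gives
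$$
\|T_U\|\lesssim_\varepsilon R^\varepsilon\delta^{\kappa/2}+\delta .
$$
It remains to take $\varepsilon=\kappa/(24C_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
If $a\theta_i\neq0$, then $\alpha_1(x_i)\lesssim\delta$. Group these cells by the dyadic size of $\alpha_1(x_i)$. Apply Proposition~\ref{prop:layer} to each group with $\alpha_1<1$, and~\eqref{eq:bulk} to the remaining cells, which occur only if $\delta\gtrsim1$. This gives $\|T_I\|\lesssim\delta^{\kappa/4}$ for every finite set $I$. Dominated convergence in $\int aW_{u,v}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The characteristic function of a convex set with nonempty interior is the limit almost everywhere of characteristic functions of smooth bounded convex domains. Since $W_{u,v}\in L^1$, it suffices to treat such domains.

The symbol $a=\chi_D$ is admissible. The cells with $\alpha_1(x_i)\ge1$ contribute $O(1)$, by~\eqref{eq:bulk} with $\delta=1$. The cells with $2^{-k}\le\alpha_1(x_i)<2^{1-k}$ contribute $O(2^{-k\kappa/4})$, by Proposition~\ref{prop:layer}. These bounds are uniform over finite sets of cells. Summing over $k\ge1$ and using dominated convergence proves the theorem.
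\end{proof}

\appendix

\section{Convex functions of two variables}\label{app}

Let $F$ be a convex function on $\R^2$ with values in $(-\infty,\infty]$, smooth in the interior of its domain. At an interior point $z$, put
$$
n(z)=\nabla F(z),\qquad P(z)=z+Jn(z),\qquad \Theta_z=\{w:F(z+w)+F(z-w)-2F(z)\le1\}.
$$
Everything below also holds with $-J$ in place of $J$.

\begin{lem}\label{lem:planar}
Let $A$ be large and $\lambda\ge1$. Let $X$ be a set of interior points. Suppose that for each $z\in X$ there are a centred ellipse $\Delta_z$, with semi-axes $\lambda$ and $1/\lambda$, and a number $\beta_z\ge1/A$, such that
$$
A^{-1}\beta_z\Delta_z\subset\Theta_z\subset A\beta_z\Delta_z,\qquad P(z)\in A(B_1+\Delta_z).
$$
Then $X$ has outer measure at most $A^C\lambda$.
\end{lem}

\begin{proof}
For two points $z,z'$ put $m=n(z)-n(z')$ and
$$
g=m\cdot(z-z')=m\cdot(P(z)-P(z'))\ge0 .
$$
If $P(z)=P(z')$, then $g=0$, so $m=0$ and $z=z'$. The Jacobian of $P$ is $1+\det F''\ge1$. Hence $|P^{-1}(S)|\le|S|$ for every Borel set $S$.

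For $w\in\Theta_z$ we have $F(z+w)\le F(z)+n(z)\cdot w+1$. Comparing with the tangent plane at $z'$ gives $\|m\|_{\Theta_z}\le1+g$. Thus, for $z\in X$,
\begin{equation}\label{eq:gap}
\beta_z\|m\|_{\Delta_z}\le A(1+g).
\end{equation}

\emph{The points with $\beta_z\ge A^3$.} We show that the long axes of their ellipses are parallel up to an angle $\lessapprox1/\lambda$. Their image under $P$ then lies in a rectangle of area $\lessapprox\lambda$, as required.

Let $z,z'$ be two such points with $\beta_{z'}\ge\beta_z$, and suppose that the angle is at least $1/\lambda$. Then $B_1\subset C(\Delta_z+\Delta_{z'})$, so $P(z)-P(z')\in CA(\Delta_z+\Delta_{z'})$. By~\eqref{eq:gap}, $g\lesssim(1+g)/A$. Hence $g\le1$, and then $|m|\le1$. It follows that $z+w=z'+w'$ for some $w\in\frac12\Theta_z$ and $w'\in\frac12\Theta_{z'}$.

Let $F_0\ge0$ be $F$ minus its tangent plane at $z$. Then $F_0\le1$ on $z+\Theta_z$, and $F_0\le g+1+\|m\|_{\Theta_{z'}}\le4$ on $z'+\Theta_{z'}$. For $v\in\frac14\Theta_{z'}$,
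$$
z\pm v=\tfrac12(z-w)+\tfrac12(z'+w'\pm2v),
$$
so $F_0(z\pm v)\le5/2$. Therefore $\Theta_{z'}\subset20\,\Theta_z$, and $\Delta_{z'}\subset20A^2\Delta_z$. The angle is again $\lessapprox1/\lambda$.

\emph{The points with $\beta_z<A^3$.} Call a set of such points a \emph{window} if its image under $n$ has diameter at most $A^5\lambda$. Since $z=P-Jn$, a window has diameter $\lessapprox\lambda$.

A window has area $\lessapprox1$. Indeed, let $\epsilon=2A^4/\lambda$. For each of its points, one of the two coordinate vectors satisfies $\epsilon e_k\notin\Theta_z$. Then $\partial_kF$ increases by at least $1/\epsilon$ between $z-\epsilon e_k$ and $z+\epsilon e_k$. On any line parallel to $e_k$, an $\epsilon$-separated set of such points has $\lessapprox\lambda\epsilon+1\lessapprox1$ elements. The area is therefore $\lessapprox\lambda\epsilon\lessapprox1$.

Now let $X'$ be any set of points with $\beta_z<A^3$ that is not a window, and let $\sigma>A^5\lambda$ be the diameter of $n(X')$. Choose two points of $n(X')$ at distance at least $\sigma/2$. Let $u$ be the unit vector along the line joining them, and let $\varpi$ be the supremum of the distances from $n(X')$ to that line. Put $b=\sup_{X'}|u\cdot P|\le2A\lambda$.

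For any three points, convexity gives $\sum n_i\cdot(z_i-z_{i+1})\ge0$ in both cyclic orders. Substituting $z=P-Jn$, we find
$$
2\operatorname{area}(n_1,n_2,n_3)\le\max\Big|\sum(n_i-n_1)\cdot(P_i-P_{i+1})\Big|\lesssim\sigma b+\varpi A\lambda ,
$$
where the maximum is over the two orders. Hence $\sigma\varpi\lesssim\sigma b+\varpi A\lambda$, and so $\varpi\lesssim b$.

If $b\le A^3$, then $P(X')$ lies in a rectangle of area $\lessapprox\lambda$, and we stop. Otherwise consider the points of $X'$ with $|u\cdot P|>b/2$. They satisfy $\|u\|_{\Delta_z}\gtrsim b/A$. Divide them into $O(A^4)$ classes, on each of which $u\cdot P$ varies by at most $b/A^4$.

For two points of one class, write $m=su+m'$ with $m'\perp u$ and $|m'|\lesssim b$. Then $g\le|s|b/A^4+CA\lambda b$, and~\eqref{eq:gap} gives
$$
|s|b/A\lesssim\|m\|_{\Delta_z}+\lambda|m'|\lesssim|s|b/A^2+A^3\lambda b .
$$
Thus $|m|\lesssim A^4\lambda$, and every class is a window.

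Remove these windows from $X'$. If what remains is not a window, its direction makes an angle $\lesssim b/(A^5\lambda)$ with $u$. Its value of $b$ is then at most $b/2+Cb/A^4\le3b/4$. So the process ends after $O(\log(A\lambda))$ steps, and the total area is $\lessapprox\lambda+\log(A\lambda)\lessapprox\lambda$.
\end{proof}

\end{document}
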